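# Asymptotic superrigidity of higher rank lattices acting on CAT(0) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a lattice in a simple Lie group of higher rank, with symmetric space M. We show that for every isometric action of Γ on any CAT(0) space, distances in an orbit are a constant multiple of distances in M, up to a uniformly sublinear error. We deduce that Γ fixes a point in every complete CAT(0) space of dimension less than dim M, which is sharp. We also deduce that Γ has Farb's property FAₙ for every n. For cocompact lattices this was known only for n below the rank.

## 1. Introduction

Throughout, $G$ is a connected semisimple Lie group with finite centre, no compact factors and real rank at least 2. The group $\Gamma<G$ is an irreducible lattice, cocompact or not. Let $M=G/K=M_1\times\dots\times M_\nu$ be the symmetric space, with irreducible factors $M_i$ and base point $o$, and put $|g|=d_M(o,go)$. For $c\in[0,\infty)^\nu$, define a $G$-invariant pseudometric on $M$ by
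$$d_c(x,y)^2=\sum_i c_i^2\,d_{M_i}(x_i,y_i)^2 .$$

All actions are isometric. The *dimension* of a CAT(0) space is the supremum of the covering dimensions of its compact subsets. This is Kleiner's geometric dimension [Kl].

### Results

**Theorem A.** *Let $\Gamma$ act on a CAT(0) space $X$. There is $c\in[0,\infty)^\nu$ such that, for every $x\in X$,*
$$d(x,\gamma x)=d_c(o,\gamma o)+o(|\gamma|)\qquad\text{as }\gamma\to\infty\text{ in }\Gamma .$$

There is no further hypothesis on the space or the action.

Write $\|\gamma\|_X=\inf_x d(x,\gamma x)$ for the translation length. Testing at the midpoint of $[x,\gamma x]$ gives $\|\gamma^2\|_X\ge 2\|\gamma\|_X$, so $\|\gamma\|_X=\lim d(x,\gamma^nx)/n$. Theorem A therefore gives
$$\|\gamma\|_X^2=\sum_i c_i^2\,\|\gamma\|_{M_i}^2\qquad\text{for every }\gamma\in\Gamma. \tag{1}$$
In particular, if $G$ is simple and one element has positive translation length, then orbit maps $\Gamma\to X$ are quasi-isometric embeddings.

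**Theorem B.** *Every action of $\Gamma$ on a complete CAT(0) space of dimension less than $\min_i\dim M_i$ has a fixed point.*

The actions on the spaces $M_i$ show that this bound is sharp.

**Theorem C.** *Let $X$ be a CAT(0) piecewise Euclidean or piecewise hyperbolic polyhedral complex with finitely many isometry types of cells, not necessarily locally finite. Every cellular action of $\Gamma$ on $X$ has a fixed point. That is, $\Gamma$ has property $\mathrm{FA}_n$ for every $n$.*

### Previous results

Superrigidity is known for several special classes of nonpositively curved targets: symmetric spaces and buildings (Margulis [Ma], Gromov–Schoen [GS]), Hadamard manifolds (Mok–Siu–Yeung [MSY], Jost–Yau [JY]), and certain infinite-dimensional manifolds (Duchesne [D]). For general CAT(0) targets there are superrigidity theorems for lattices in products (Monod [Mo], Gelander–Karlsson–Margulis [GKM]) and for some non-uniform lattices such as $\mathrm{SL}_n(\mathbb Z)$ (Caprace–Monod [CM]). These do not cover cocompact lattices in simple groups, which are the main new case here.

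Farb [Fa] introduced $\mathrm{FA}_n$ and proved it, in dimensions controlled by the rational rank, for many arithmetic groups containing unipotent elements. He also records that, by an argument of Shalom, $\mathrm{SL}_m(\mathbb Z)$ with $m\geq3$ has $\mathrm{FA}_n$ for all $n$. Frączyk and Lowe [FL] proved $\mathrm{FA}_{\lfloor m/8\rfloor-1}$ for cocompact lattices in $\mathrm{SL}_m(\mathbb R)$.

The best general result I know is that of Bader, Bader, Bader and Sauer [BBBS], who proved Farb's conjecture: if $G$ has property (T), then $\Gamma$ has $\mathrm{FA}_{n}$ for $n<\operatorname{rank}G$. Their work also covers contractible complexes without a curvature condition, and $p$-adic groups. Neither is treated here.

For a cocompact lattice in $\mathrm{SL}_m(\mathbb R)$, fixed points were thus known on CAT(0) complexes of dimension at most $m-2$. Theorem C removes the bound. Theorem B covers arbitrary complete CAT(0) spaces in the optimal range of dimensions, namely those below $m(m+1)/2-1$.

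### Method

We start from the idea of Haettel's proof [H] that higher rank lattices act elementarily on Gromov-hyperbolic spaces. He induces the action to $G$ and uses the Weyl group to control the linear growth along flats. He then passes to an asymptotic cone and compares flats that meet along walls. When the growth vanishes, a theorem on random walks finishes the proof.

For CAT(0) targets the growth need not vanish, and induction describes only Haar-typical flats, whereas Theorem A concerns every $\gamma$. We bridge this gap in three steps.

1. After an exponentially small random perturbation, any flat is typical far from its origin, by exponential mixing.
2. In the asymptotic cone, this far part extends uniquely to a whole flat. The extension has a well-defined centre.
3. Flats sharing a singular line have the same centre, and the centralizers of singular lines generate $G$. So the centre can be computed on a typical flat.

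The use of centralizers of singular elements, here and in §6, goes back to Margulis [Ma].

## 2. The induced length function

Let $\Omega=\Gamma\backslash G$, with invariant probability measure $\mu$, and normalize Haar measure on $G$ accordingly. We identify functions on $\Omega$ with left $\Gamma$-invariant functions on $G$. Put $\operatorname{ht}(g)=\min_{\gamma\in\Gamma}|\gamma g|$. Let $\mathfrak a=\bigoplus\mathfrak a_i$ be a Cartan subspace, so that $G=Ke^{\mathfrak a}K$. Give it the Euclidean norm $|H|=|e^H|$.

We use four standard facts.

* **(F1)** $\Gamma$ is finitely generated, and $\gamma\mapsto\gamma o$ is a quasi-isometric embedding [LMR].
* **(F2)** $\operatorname{ht}\in L^1(\Omega)$. In fact it has exponential tails [KM].
* **(F3)** There are $r\in\mathbb N$ and $\beta,C>0$ such that, for smooth functions $\varphi,\chi$ on $\Omega$ that are bounded together with their derivatives, and for all $h\in G$,
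$$\Big|\int\varphi(\omega)\chi(\omega h)\,d\mu-\int\varphi\,d\mu\int\chi\,d\mu\Big|\le Ce^{-\beta|h|}\,\|\varphi\|_{C^r}\|\chi\|_{C^r}.$$
Derivatives are taken along left-invariant vector fields. See [KaS, §3] and [KM, §3], and see [KeS] for the strong spectral gap of irreducible lattices. In particular, $e^H$ acts ergodically on $\Omega$ for every $H\neq0$.
* **(F4)** Every action of $\Gamma$ on a finite-dimensional Euclidean space has a fixed point [Ma, Ch. IX]. For simple $G$ this follows from property (T).

Let $\Gamma$ act on a CAT(0) space $X$, and fix $x_0\in X$. In §§2–4 we replace $X$ by the closed convex hull of $\Gamma x_0$ in its completion. So $X$ is complete and separable.

Choose a Borel fundamental domain $\mathcal D\ni e$ for $\Gamma$ in $G$ on which $|g|=\operatorname{ht}(g)$. Define $F:G\to X$ by $F(\gamma g)=\gamma x_0$ for $g\in\mathcal D$, and put
$$D(g,h)=d(F(g),F(gh)),\qquad \ell(h)=\int_\Omega D(\omega,h)\,d\mu(\omega).$$
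Thus $\ell$ is the displacement function of the induced action used in [H].

If $g\in\gamma\mathcal D$ and $gh\in\gamma'\mathcal D$, then
$$|\gamma^{-1}\gamma'|\le \operatorname{ht}(g)+|h|+\operatorname{ht}(gh)\le2\operatorname{ht}(g)+2|h|.$$
So (F1) gives a constant $C_0$ with
$$D(g,h)\le C_0\,(|h|+\operatorname{ht}(g)+1). \tag{2}$$
Hence $\ell$ is finite and locally bounded. It is symmetric and subadditive because $\mu$ is invariant. Moreover $\ell(h)\to0$ as $h\to e$, by (2), (F2) and the fact that the measure of $\mathcal D\setminus\mathcal Dh^{-1}$ tends to 0.

**Lemma 2.1.** *There is $c\in[0,\infty)^\nu$ such that, with $N(H)=d_c(o,e^Ho)$, we have for each $H\in\mathfrak a$*
$$t^{-1}D(\cdot\,,e^{tH})\to N(H)\quad\text{in }L^1(\Omega)\text{ as }t\to\infty .$$

*Proof.* By Kingman's theorem, ergodicity and (2), the convergence holds with $N(H)=\lim \ell(e^{tH})/t$. Since $\ell$ is symmetric and subadditive, $N$ is a seminorm invariant under the Weyl group.

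In a CAT(0) quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides. Apply this to the images under $F$ of $g,\ ge^{tH},\ ge^{t(H+H')},\ ge^{tH'}$. All six distances, divided by $t$, converge in measure on $\Omega$. We obtain
$$N(H+H')^2+N(H-H')^2\le 2N(H)^2+2N(H')^2 .$$
Replacing $(H,H')$ by $(H+H',H-H')$ gives the reverse inequality. So $N^2$ is a Weyl-invariant quadratic form, and therefore equals $\sum c_i^2|H_i|^2$ for some $c$. ∎

From now on, $c$ and $N$ are those given by this lemma.

## 3. Filling in a flat

Call a map $f$ from a subset of $\mathfrak a$ to a metric space *$N$-isometric* if $d(f(z),f(w))=N(z-w)$ for all $z,w$ in its domain. The next lemma uses $\dim\mathfrak a\ge2$.

**Lemma 3.1.** *Let $Z$ be CAT(0), let $R>0$, and let $f:\mathfrak a\to Z$ satisfy*
$$d(f(z),f(w))=N(z-w)\quad\text{whenever } |z|\ge R\text{ and }|z-w|\le1 .$$
*Then $f$ agrees on $\{|z|\ge2R\}$ with an $N$-isometric map $\hat f:\mathfrak a\to Z$. This is the only $N$-isometric map that agrees with $f$ outside a bounded set.*

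*Proof.* We use the following observation three times.

$(*)$ Let $\sigma:\mathbb R\to Z$ satisfy $d(\sigma(s),\sigma(t))=|s-t|N(v)$. For $x\in Z$ and $y\in\mathfrak a$, the function
$$t\mapsto d(\sigma(t),x)^2-N(y+tv)^2$$
is convex, by the CAT(0) inequality. So if it vanishes for all large $|t|$, it vanishes identically.

Let $U$ be the open ball of radius $R$ about $0$. Local geodesics in $Z$ are geodesics, so $f$ is $N$-isometric on each segment that misses $U$.

Suppose $|z|,|w|\ge2R$ and $[z,w]$ meets $U$. Put $u=(z-w)/|z-w|$ and choose a unit vector $v\perp u$. The line through $z$ and $w$ passes within $R$ of $0$, so $|\langle z,u\rangle|>R$ and $|\langle w,u\rangle|>R$. In particular, the line $z+\mathbb Rv$ misses $U$.

For large $|t|$ the segment $[w,z+tv]$ also misses $U$. Indeed, a point $w+s(z-w)+stv$ of this segment lying in $U$ would have $s=O(1/|t|)$. Its $u$-coordinate would then be close to $\langle w,u\rangle$, which is impossible.

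Applying $(*)$ to $\sigma(t)=f(z+tv)$ and $x=f(w)$ gives $d(f(z),f(w))=N(z-w)$. Thus $f$ is $N$-isometric on $\{|z|\ge2R\}$.

Now fix any unit vector $v$. On each line parallel to $v$, extend $f$ across the ball of radius $2R$ by a geodesic of constant speed. This defines $\hat f$, which is $N$-isometric on each such line. By $(*)$, we have $d(\hat f(z),\hat f(w))=N(z-w)$ for all $z$ when $|w|\ge2R$. Applying $(*)$ again, in the variable $w$, gives this for all $z$ and $w$.

Uniqueness holds because $\hat f(z)$ must be the midpoint of $f(z+tv)$ and $f(z-tv)$ for large $t$. ∎

## 4. Proof of Theorem A

We prove a stronger statement, which also covers points in the cusps. Theorem A follows by taking $L=|\gamma|$.

**Theorem 4.1.** *There are maps $F_L:\{p\in G:|p|\le L\}\to X$, for $L\geq1$, and positive numbers $\varepsilon(L)\to0$, such that*
$$\big|d(F_L(p),F_L(p'))-d_c(po,p'o)\big|\le\varepsilon(L)L,\qquad d(F_L(\gamma),\gamma x_0)\le\varepsilon(L)L$$
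*for all $p,p'\in G$ and $\gamma\in\Gamma$ in the domain.*

### 4.1. Random points in an asymptotic cone

Let $V_\delta$ be the $\delta$-ball about $e$ for a left-invariant Riemannian metric on $G$. For $0<\delta\le1$, choose a smooth probability density $\varphi_\delta$ supported in $V_\delta$. We can do this so that, for some constant $a\geq1$, all left- or right-invariant derivatives of $\varphi_\delta$ of order at most $r$ are bounded by $a\delta^{-a}$. Since $\|\mathrm{Ad}\,h\|$ grows at most exponentially in $|h|$, we can also assume that
$$h^{-1}V_\delta h\subset V_{a\delta e^{a|h|}}\qquad(h\in G). \tag{3}$$

Fix a sequence $L_n\to\infty$, a nonprincipal ultrafilter, and a probability space $\Theta$ carrying the random variables below. The space $L^2(\Theta;X)$ is CAT(0), and midpoints in it are computed pointwise [St]. Let $Z$ be its asymptotic cone with scales $L_n$, based at the constant map $x_0$. Then $Z$ is CAT(0). We write $[\,\cdot\,]$ for the point of $Z$ represented by a sequence of random points of $X$.

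Let $\mathbf g=(g_n)$ be a sequence of random elements of $G$ with $|g_n|=O(L_n)$ uniformly. By (2), the formula
$$f_{\mathbf g}(z)=[F(g_ne^{L_nz})]$$
defines a map $f_{\mathbf g}:\mathfrak a\to Z$. All the random distances we consider are uniformly $O(L_n)$. So if such a distance divided by $L_n$ converges in probability to a constant, that constant is the corresponding distance in $Z$.

**Definition.** The sequence $\mathbf g$ is *diffuse*, with constant $B$, if $g_n=p_nu_nq_n$, where

* $p_n$ is deterministic and $|p_n|\le BL_n$;
* $u_n$ has density $\varphi_{\delta_n}$, with $e^{-BL_n}\le\delta_n\le1$;
* $q_n$ is independent of $u_n$, and $|q_n|\le BL_n$ almost surely.

**Lemma 4.2.** *For each $B$ there is $R=R(B)$ with the following property. If $\mathbf g$ is diffuse with constant $B$ and $|z|\ge R$, then*

1. *$\operatorname{ht}(g_ne^{L_nz})/L_n\to0$ in probability;*
2. *$d(f_{\mathbf g}(z),f_{\mathbf g}(z+H))=N(H)$ whenever $|H|\le1$.*

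*Proof.* Fix $H$ with $|H|\le1$. Put $h_n=e^{L_nH}$ and
$$\Lambda_n(\omega)=\operatorname{ht}(\omega)+\operatorname{ht}(\omega h_n)+|D(\omega,h_n)-L_nN(H)| .$$
By (F2) and Lemma 2.1, $\Lambda_n/L_n\to0$ in $L^1(\Omega)$. It suffices to show that $\Lambda_n(g_ne^{L_nz})/L_n\to0$ in probability.

*Smoothing.* Let $\eta_n=e^{-(a+1)L_n}$ and $v\in V_{\eta_n}$. By (3), $v'=h_n^{-1}vh_n$ lies in $V_1$ for large $n$. Also
$$|D(\omega v,h_n)-D(\omega,h_n)|\le D(\omega,v)+D(\omega h_n,v').$$
With (2) this gives $\Lambda_n(\omega v)\le C_1(\Lambda_n(\omega)+1)$ for a constant $C_1\ge1$. Since $V_{\eta_n}$ is symmetric, the same holds with $\omega$ and $\omega v$ exchanged. Define
$$\chi_n(\omega)=\int_G\min\{1,\Lambda_n(\omega v)/L_n\}\,\varphi_{\eta_n}(v)\,dv .$$
For large $n$ we then have
$$\min\{1,\Lambda_n/L_n\}\le C_1(\chi_n+1/L_n),\qquad \|\chi_n\|_{C^r}\le e^{a'L_n},$$
where $a'$ depends only on $a$. Moreover $\int\chi_n\,d\mu\to0$.

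*Mixing.* The random point $\Gamma p_nu_n\in\Omega$ has density
$$\rho_n(g)=\sum_{\gamma\in\Gamma}\varphi_{\delta_n}(p_n^{-1}\gamma g).$$
The number of nonzero terms is at most $\#(\Gamma\cap p_nV_2p_n^{-1})$. This is at most exponential in $L_n$, because elements of that set satisfy $|\gamma|\le2BL_n+O(1)$. So $\|\rho_n\|_{C^r}\le e^{B'L_n}$ for large $n$, where $B'$ depends only on $B$ and our fixed data.

Condition on $q_n$ and apply (F3) with $h=q_ne^{L_nz}$. Since $|h|\ge(|z|-B)L_n$, we get
$$\mathbb E\,\chi_n(g_ne^{L_nz})\le\int\chi_n\,d\mu+Ce^{(a'+B'-\beta(|z|-B))L_n}.$$
This tends to 0 when $|z|\ge R:=B+(a'+B'+1)/\beta$. ∎

### 4.2. Centres

For diffuse $\mathbf g$, Lemmas 3.1 and 4.2 give an $N$-isometric map $\hat f_{\mathbf g}:\mathfrak a\to Z$. Define the *centre* of $\mathbf g$ by
$$\Phi(g_n)=\hat f_{\mathbf g}(0).$$
For $g\in G$ and $H\in\mathfrak a$, let $m_H(g)\in X$ be the midpoint of $F(ge^H)$ and $F(ge^{-H})$. Then
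$$\Phi(g_n)=[m_{L_nH}(g_n)]\qquad\text{for every }H\text{ with }|H|\ge2R(B). \tag{4}$$
The freedom to choose the direction of $H$ in (4) is the key to the next lemma.

**Lemma 4.3.** *Let $g_n=p_nu_nq_n$ be diffuse.*

1. *For $z\in\mathfrak a$, we have $d(\Phi(g_n),\Phi(g_ne^{L_nz}))=N(z)$.*
2. *Let $b_n$ be random elements with $|b_n|=o(L_n)$ uniformly, such that $(q_n,b_n)$ is independent of $u_n$. Then $\Phi(g_nb_n)=\Phi(g_n)$.*
3. *Let $g_n',h_n,h_n'$ also be diffuse. If the total variation distance between the laws of $(g_n,g_n')$ and $(h_n,h_n')$ tends to 0, then $d(\Phi(g_n),\Phi(g_n'))=d(\Phi(h_n),\Phi(h_n'))$.*

*Proof.* (1) The sequence $g_ne^{L_nz}$ is diffuse, and its associated map is $f_{\mathbf g}(z+\cdot)$. By uniqueness in Lemma 3.1, its centre is $\hat f_{\mathbf g}(z)$.

(2) Suppose first that all the $b_n$ centralize a fixed nonzero $H\in\mathfrak a$. Rescale $H$ so that (4) applies to both diffuse sequences $g_n$ and $g_nb_n$. Then
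$$d\big(F(g_ne^{\pm L_nH}),F(g_nb_ne^{\pm L_nH})\big)=D(g_ne^{\pm L_nH},b_n).$$
By (2) and Lemma 4.2(1), this is $o(L_n)$ in probability. So the two centres are midpoints of the same pair of points of $Z$, and they coincide.

For the general case, choose a basis of the Lie algebra of $G$ consisting of joint eigenvectors of $\operatorname{ad}\mathfrak a$. As $\dim\mathfrak a\ge2$, each basis vector commutes with some nonzero element of $\mathfrak a$. Since $G$ is connected and $K$ is compact, there is a finite list $Y_1,\dots,Y_J$ of basis vectors, with repetitions, such that every $k\in K$ can be written as
$$k=e^{t_1Y_1}\cdots e^{t_JY_J},\qquad |t_j|\le1 .$$
Combine this with $G=Ke^{\mathfrak a}K$, making all choices Borel. We obtain a factorization of $b_n$ into $2J+1$ factors. Each is a Borel function of $b_n$, has size $o(L_n)$, and centralizes a fixed nonzero element of $\mathfrak a$. Apply the first case to the factors one at a time.

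(3) This follows from (4), since the distances involved are uniformly $O(L_n)$. ∎

### 4.3. Proof of Theorem 4.1

Let $b$ be a random element with density $\varphi_1$. Fix $H_0\in\mathfrak a$ with $|H_0|\ge2R(1)$, noting that $R(1)$ does not depend on the sequence $(L_n)$. Let $F_L(p)$ be the barycentre of $m_{LH_0}(pb)$, that is, the point minimizing
$$x\mapsto\mathbb E\,d(x,m_{LH_0}(pb))^2 .$$

Take arbitrary sequences $L_n\to\infty$ and $p_n,p_n'\in G$ with $|p_n|,|p_n'|\le L_n$. Write
$$q_n=p_n^{-1}p_n'=k_ne^{L_nz_n}k_n',\qquad k_n,k_n'\in K,\quad z_n\in\mathfrak a .$$
Pass to a subsequence along which $z_n\to z$. Then $d_c(p_no,p_n'o)/L_n\to N(z)$. As the sequences are arbitrary, it suffices to prove the following two statements in $Z$:
$$d\big([F_{L_n}(p_n)],[F_{L_n}(p_n')]\big)=N(z), \tag{5}$$
$$[F_{L_n}(p_n)]=[p_nx_0]\quad\text{if all }p_n\in\Gamma. \tag{6}$$

Let $u_n$ be independent of $b$, with density $\varphi_{\delta_n}$, where $\delta_n=e^{-(2a+1)L_n}$.

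*Step 1: the size of the perturbation does not matter.* We claim that
$$\Phi(p_nu_n)=\Phi(p_nb),\qquad \Phi(p_nu_nq_n)=\Phi(p_n'b). \tag{7}$$
By (3), $u_n'=q_n^{-1}u_nq_n$ tends to $e$ uniformly. Translation is continuous in $L^1(G)$, so the total variation distance between the laws of $(u_n,u_n'b)$ and $(u_n,b)$ tends to 0. Since $p_nu_nq_nb=p_n'u_n'b$, parts (3) and (2) of Lemma 4.3 give
$$d\big(\Phi(p_nu_nq_n),\Phi(p_n'b)\big)=d\big(\Phi(p_nu_nq_n),\Phi(p_nu_nq_nb)\big)=0 .$$
This is the second identity in (7). The same argument with $q_n$ replaced by $e$ gives the first.

*Step 2: the centres are deterministic.* By (4) and (7), the point $[m_{L_nH_0}(p_nb)]$ is also represented by random points $y_n$ that depend only on $u_n$. They are independent of $b$, so the definition of the barycentre gives
$$\mathbb E\,d\big(F_{L_n}(p_n),m_{L_nH_0}(p_nb)\big)^2\le\mathbb E\,d\big(y_n,m_{L_nH_0}(p_nb)\big)^2 .$$
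The right side is $o(L_n^2)$ along the ultrafilter. Hence $[F_{L_n}(p_n)]=\Phi(p_nb)$. The same holds for $p_n'$.

*Step 3: proof of (5).* By Lemma 4.3(2),
$$\Phi(p_nu_n)=\Phi(p_nu_nk_n),\qquad \Phi(p_nu_nk_ne^{L_nz})=\Phi(p_nu_nq_n).$$
For the second equality take $b_n=e^{L_n(z_n-z)}k_n'$. By Lemma 4.3(1), these two points are at distance $N(z)$. Steps 1 and 2 now give (5).

*Step 4: proof of (6).* If $p_n\in\Gamma$, then $\Gamma p_nb=\Gamma b$ has a fixed bounded density on $\Omega$. Its right translates have densities with the same bound. So Lemma 2.1 shows that $f_{(p_nb)}$ is $N$-isometric on all of $\mathfrak a$. It therefore equals its own extension, and
$$\Phi(p_nb)=[F(p_nb)]=[p_nF(b)]=[p_nx_0].$$
With Step 2, this proves (6). Theorem 4.1 and Theorem A follow. ∎

## 5. Proof of Theorem B

We use two facts about the dimension of complete CAT(0) spaces. First, $\dim(\mathbb R\times X')=1+\dim X'$. Second, an ultralimit of spaces of dimension at most $m$ has dimension at most $m$ ([Ly, Lemma 11.1]; see also [CL]). In particular, a finite-dimensional space has finite telescopic dimension, meaning that its asymptotic cones have bounded dimension.

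We also use the following special case of a theorem of Izeki [I].

> Let a finitely generated group act on a complete CAT(0) space $X$ of finite telescopic dimension. Suppose the simple random walk $w_n$ for a finite symmetric generating set satisfies $\mathbb E\,d(x,w_nx)=o(n)$. Then the group fixes a point of $\partial X$, or preserves a convex subset isometric to $\mathbb R^j$ for some $j\ge0$.

Fix a finite symmetric generating set $\Sigma$ of $\Gamma$, and put $\Delta(x)=\max_{\gamma\in\Sigma}d(x,\gamma x)$.

**Lemma 5.1.** *Let $\Gamma$ act on a finite-dimensional complete CAT(0) space $X$ with $d(x,\gamma x)=o(|\gamma|)$. Then $\inf_X\Delta=0$.*

*Proof.* We induct on $\dim X$. If $\dim X=0$, then $X$ is a point. In general Izeki's theorem applies. If $\Gamma$ preserves a flat, it fixes a point by (F4).

Otherwise $\Gamma$ fixes the endpoint of a ray $\rho$, and we pass to the usual transverse space at that endpoint (compare [CL]). By convexity,
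$$d(\rho(t),\gamma\rho(t))\le d(\rho(0),\gamma\rho(0))\qquad(t\ge0).$$
So $\Gamma$ acts on the ultralimit $X^*$ of the pointed spaces $(X,\rho(n))$, and this action again has sublinear orbits. It sends the line $t\mapsto[\rho(n+t)]$ to parallel lines with the same orientation.

The parallel set of this line is closed, convex and invariant, and splits as $\mathbb R\times X'$ [BH, II.2.14]. The action on $\mathbb R$ is by translations, so it is trivial by (F4). Thus $\Gamma$ preserves $\{0\}\times X'$, whose dimension is less than $\dim X$. By induction $\inf_{X^*}\Delta=0$, which implies $\inf_X\Delta=0$. ∎

**Lemma 5.2.** *If $\Gamma$ acts on a complete CAT(0) space $X$ and $c_i>0$, then $\dim X\ge\dim M_i$.*

*Proof.* Put $m=\dim M_i$ and $\varepsilon=\varepsilon(L)$, and view $M_i$ as a subspace of $M$ through $o$. Consider the cube
$$Q=[-L/\sqrt m,\,L/\sqrt m]^m\subset T_oM_i .$$
For $y\in Q$, choose $p_y\in G$ with $p_yo=\exp_o y$, and put $\theta(y)=F_L(p_y)$.

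Triangulate $Q$ so finely that the image of each simplex under $\exp_o$ has diameter at most $\varepsilon L/c_i$. By Theorem 4.1, its image under $\theta$ has diameter at most $2\varepsilon L$. Extend $\theta$ from the vertices by iterated geodesic coning. This gives a continuous map $\bar\theta:Q\to X$ that sends each simplex into the convex hull of the images of its vertices.

Balls are convex, so $d(\theta(y),\bar\theta(y))\le2\varepsilon L$. Since $\exp_o$ does not decrease distances,
$$d(\bar\theta(y),\bar\theta(y'))\ge c_i|y-y'|-5\varepsilon L .$$

Suppose $\dim X<m$. Then the compact set $\bar\theta(Q)$ has a finite open cover of multiplicity at most $m$ by sets of diameter at most 1. By Lebesgue's covering theorem, the preimage of one of these sets meets two opposite faces of $Q$. Hence
$$2c_iL/\sqrt m\le5\varepsilon(L)L+1,$$
which is false for large $L$. ∎

*Proof of Theorem B.* Suppose there is no fixed point. We use a standard rescaling argument, found for instance in [Sh].

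For each $n$ there is $x_n$ such that $\Delta\ge\Delta(x_n)/2$ on the ball of radius $n\Delta(x_n)$ about $x_n$. Otherwise we could halve $\Delta$ repeatedly along a Cauchy sequence, and its limit would be fixed.

The group $\Gamma$ acts on the ultralimit of the pointed spaces $(X,d/\Delta(x_n),x_n)$, and $\Delta\ge1/2$ everywhere on it. This ultralimit has dimension less than every $\dim M_i$. So $c=0$ for the new action, by Lemma 5.2. Theorem A and Lemma 5.1 then give $\inf\Delta=0$, a contradiction. ∎

## 6. Proof of Theorem C

We first show that an action with $c\ne0$ produces approximate continuous symmetries of $X$. This holds for any CAT(0) space.

**Lemma 6.1.** *Suppose $c\ne0$. Then there exist*

* *a connected Lie group $S$ with Lie algebra $\mathfrak{sl}_2(\mathbb R)$, and a countable dense subgroup $S_0$;*
* *a nonzero continuous symmetric subadditive function $\psi:S\to[0,\infty)$ with $\psi(e)=0$;*
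* *maps $x_n:S_0\to X$ with $d(x_n(s),x_n(s'))\to\psi(s^{-1}s')$ for all $s,s'\in S_0$.*

*Proof.* Choose a restricted root $\alpha$ belonging to a factor with $c_i>0$. Let $S<G$ be the connected subgroup given by an $\mathfrak{sl}_2$-triple for $\alpha$, with semisimple element $H_\alpha\in\mathfrak a_i$. Choose $H\neq0$ in $\ker\alpha$. Then $\tau=e^H$ commutes with $S$ and acts ergodically on $\Omega$. Let $S_0=\{s_1,s_2,\dots\}$ be a countable dense subgroup of $S$.

Taking midpoints in pairs, repeatedly, defines an equivariant average of $2^j$ points of $X$. By convexity of the metric,
$$d\big(\operatorname{av}(y_k),\operatorname{av}(y_k')\big)\le2^{-j}\sum_k d(y_k,y_k').$$
Put $F^{(1)}=F$ and define inductively
$$F^{(n+1)}(g)=\operatorname{av}\big(F^{(n)}(g\tau^k):0\le k<2^{j_n}\big),$$
where $j_n$ is chosen below. These maps are $\Gamma$-equivariant, and $d(F^{(n)},F)\in L^1(\Omega)$. Define $D_n$ and $\ell_n$ from $F^{(n)}$ as in §2. For $s\in S$,
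$$D_{n+1}(\omega,s)\le A_n(\omega,s):=2^{-j_n}\sum_kD_n(\omega\tau^k,s).$$
By the mean ergodic theorem, we can choose $j_n$ so that $\|A_n(\cdot,s)-\ell_n(s)\|_1\le1/n$ for $s=s_1,\dots,s_n$.

On $S$, the functions $\ell_n$ decrease to a symmetric subadditive function $\psi\le\ell$. It is continuous, because $\ell(s)\to0$ as $s\to e$. It is also nonzero: each $\ell_n-\ell$ is bounded, so
$$\ell_n(e^{H_\alpha})\ge\lim_k\ell_n(e^{kH_\alpha})/k=N(H_\alpha)>0 .$$

Now
$$\|A_n(\cdot,s)-D_{n+1}(\cdot,s)\|_1=\ell_n(s)-\ell_{n+1}(s)\to0.$$
Hence $D_n(\cdot,s)\to\psi(s)$ in $L^1$ for each $s\in S_0$. Pass to a subsequence along which all these convergences hold almost everywhere. Then, for almost every $g$, the maps $x_n(s)=F^{(n)}(gs)$ have the required property. ∎

Now let $X$ be as in Theorem C. It is complete and finite-dimensional. After barycentric subdivision we may assume it is simplicial [BH, I.7]. Write $X^{(j)}$ for its $j$-skeleton.

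Say that a sequence $(x_n)$ in $X$ has *type $j$* if $\lim_n d(x_n,X^{(k)})$ exists for every $k$, and $j$ is the least index for which this limit is 0. Every sequence has a subsequence of some type.

**Lemma 6.2.** *If $(x_n)$ has type $j$, there are $\eta>0$ and $j$-simplices $\sigma_n$ with $d(x_n,\sigma_n)\to0$ such that, for large $n$, every simplex meeting $B(x_n,\eta)$ contains $\sigma_n$. In particular, if $\gamma_n\in\Gamma$ and $d(x_n,\gamma_nx_n)\to0$, then $\gamma_n\sigma_n=\sigma_n$ for large $n$.*

*Proof.* Choose $y_n\in X^{(j)}$ with $d(x_n,y_n)\to0$. For large $n$, the point $y_n$ lies in a $j$-simplex $\sigma_n$, at distance bounded below from its boundary.

There are finitely many shapes. So there is $\eta>0$ such that, within each simplex containing $\sigma_n$, the point $y_n$ is at distance at least $2\eta$ from every face not containing it. By [BH, I.7.9], every simplex meeting $B(y_n,2\eta)$ contains $y_n$, and hence contains $\sigma_n$. This gives the first assertion. For the second, apply the first to the simplex $\gamma_n\sigma_n$. ∎

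*Proof of Theorem C.* It suffices to show that $c=0$. Indeed, Theorem A and Lemma 5.1 then give points with $\Delta(x_n)\to0$. By Lemma 6.2, all the generators preserve a common simplex, so $\Gamma$ fixes its circumcentre.

Suppose then that $c\ne0$.

*The piecewise Euclidean case.* Take the data of Lemma 6.1. Pass to a subsequence so that $(x_n(s))$ has a type for every $s\in S_0$. After a left translation in $S_0$, we may assume that the largest type, $j$, occurs at $s=e$. Let $\sigma_n$ and $\eta$ be given by Lemma 6.2 for $(x_n(e))$, and put $W=\{s\in S:\psi(s)<\eta\}$.

For $s\in W\cap S_0$, the point $x_n(s)$ is within $o(1)$ of a simplex of dimension at most $j$. For large $n$ that simplex meets $B(x_n(e),\eta)$, so it equals $\sigma_n$. Simplices embed isometrically in $X$, since local geodesics are geodesics. Taking limits and extending by continuity, we obtain a continuous map $\theta:W\to\mathbb R^j$ with
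$$|\theta(s)-\theta(s')|=\psi(s^{-1}s').$$

The affine span $E$ of $\theta(W')$ is the same for all sufficiently small neighbourhoods $W'$ of $e$. For $s$ near $e$, the rule $\theta(s')\mapsto\theta(ss')$, with $s'$ near $e$, preserves distances. It therefore extends uniquely to an isometry of $E$. This defines a continuous local homomorphism $S\to\operatorname{Isom}(E)$.

Every Lie algebra homomorphism $\mathfrak{sl}_2(\mathbb R)\to\mathfrak{so}(E)\ltimes E$ is zero. So $\theta$ is constant near $e$, and $\psi$ vanishes near $e$. As $S$ is connected and $\psi$ is subadditive, $\psi=0$. This contradicts Lemma 6.1.

*The piecewise hyperbolic case.* Being uniquely geodesic, $X$ is CAT($-1$) [BH, II.5.4]. If the quadratic form $N^2$ had rank at least 2, Lemma 2.1 would give quadruples in $X$ that approximate, with error $o(t)$, the vertices of a Euclidean square of side $t\to\infty$. This is impossible in a Gromov-hyperbolic space.

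So exactly one $c_i$ is nonzero, and $M_i$ has rank one. Then $G$ is not simple, and by irreducibility $\Gamma$ has dense image in $\operatorname{Isom}(M_i)^\circ$. By (1), there are $\gamma_n\in\Gamma$ with $0<\|\gamma_n\|_X\to0$. By Lemma 6.2, some $\gamma_n$ preserves a simplex and so has a fixed point, a contradiction. ∎
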